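\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\fP}{\mathfrak P}
\newcommand{\rP}{\mathrm P}
\newcommand{\rU}{\mathrm U}
\newcommand{\Fb}{\mathbf F}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\n}{^{(n)}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dBL}{d_{\mathrm{BL}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
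\DeclareMathOperator{\artanh}{artanh}

\title{Smooth Quantiles on Every Compact Riemannian Manifold\\
\large measure transportation without curvature conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantile regions defined by measure transportation have the intended topology
when the transport maps are homeomorphisms. With the squared geodesic distance
as cost, this can be guaranteed only on special manifolds of nonnegative
curvature. We show that a change of cost removes the restriction altogether. On
every compact Riemannian manifold without boundary, the cost
$\lambda^{-2}\log\cosh(\lambda d)$ satisfies the strong Ma--Trudinger--Wang
condition and has uniformly convex injectivity domains, as soon as $\lambda$
exceeds an absolute constant times the curvature scale. Optimal maps between
densities bounded above and below are then bi-H\"older homeomorphisms. Between
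smooth positive densities, they avoid the cut locus and are smooth
diffeomorphisms. No condition is imposed on the sign of the curvature, the cut
locus, or the topology. We obtain isometry-equivariant quantile functions,
distribution-free ranks, a Glivenko--Cantelli theorem, and consistent quantile
regression on all such manifolds.
\end{abstract}

\section{Measure transportation and curvature}\label{sec1}

Throughout, $(\M,g)$ is a connected $C^\infty$ Riemannian manifold of dimension
$p\ge2$, compact and without boundary. We write $d$ for its geodesic distance,
$D$ for its diameter, $R$ for its curvature tensor, and $\rU$ for its normalized
volume measure. Given a cost $c$ on $\M\times\M$, a \emph{plan} between two
probability measures $\mu$ and $\nu$ is a measure on $\M\times\M$ with these
marginals. It is \emph{optimal} if it minimizes the integral of $c$. A map whose
graph carries an optimal plan is an \emph{optimal map}.

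Extending the constructions of \citet{CGHH} and \citet{HdBCM} in Euclidean space
and of \citet{HLV} on spheres, \citet{HL} define the distribution function of a
law $\rP$ on $\M$ as the optimal map from $\rP$ to $\rU$ for $c=d^2/2$, and its
quantile function as the inverse of that map. For absolutely continuous $\rP$,
both exist almost everywhere \citep{McCann}. The topology of quantile regions and
the uniform consistency of their estimators, however, rest on the continuity of
these maps. Hallin and Liu therefore assume that the cost-sectional curvature of
\citet{MTW} is nonnegative (the weak MTW condition), that injectivity domains are
convex, and that the optimal map stays away from the cut locus. Their examples
are products of spheres and circles.

For $d^2/2$, little more can be hoped for. Continuity of the optimal maps between
all smooth positive densities requires the weak MTW condition, which requires
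nonnegative sectional curvature \citep{Loeper09,FRV}; even positive curvature is
not enough \citep{Kim}. No metric on an orientable surface of genus two
qualifies, for instance. Smoothness is known for flat tori \citep{CE}, round
spheres \citep{Loeper11}, their products \citep{FKM}, and nearly spherical
manifolds \citep{DG,GY}; see also \citet{LV}. Recently, \citet{OAIa,OAIb} proved
that the weak MTW condition for $d^2/2$ implies convexity of the injectivity
domains and bi-H\"older continuity of optimal maps between densities bounded
above and below. On a general manifold, one has smoothness outside a closed null
set \citep{DPF}, and smoothness between densities that are close to each other
\citep{Warren}.

This leaves a basic question: does an arbitrary $\M$ admit \emph{some} intrinsic
cost for which optimal transport is regular? We prove that it does. The cost is
\begin{equation}\label{cost}
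c_\lambda(x,y):=\lambda^{-2}\log\cosh\big(\lambda\, d(x,y)\big),\qquad\lambda>0,
\end{equation}
a smooth version of Huber's loss. It behaves like $d^2/2$ at distances below
$1/\lambda$ and grows linearly beyond. The only requirement is
$\lambda\ge C_0\,\kappa(\M)$, where $C_0$ is an absolute constant and
\[
\kappa(\M):=\max_{k=0,1,2}\|\nabla^kR\|^{1/(k+2)}.
\]
Here $\|\cdot\|$ is the supremum of the absolute value of a tensor over unit
vectors. The threshold involves neither the dimension, nor the diameter, nor the
injectivity radius. Theorems~\ref{thm:geo} and~\ref{thm:reg} are the precise
statements.

The closest earlier result is that of \citet{LeeLi}. They computed the MTW tensor
of functions of the distance in \emph{constant} curvature, away from the cut
locus, and found that $\log\cosh d$ satisfies the weak condition, and two other
costs the strong one, in curvature $-1$. The cost $\log\cosh d$ also arises in
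the prescription of Gauss curvature on hyperbolic orbifolds \citep{Bertrand}. In
Euclidean space, the related cost $(\epsilon^2+|x-y|^2)^{1/2}$ is known to
satisfy the strong condition \citep{MTW,LSW}. These verifications use explicit
formulas. What is needed here is an estimate that holds in variable curvature and
is uniform up to conjugate points.

We close this section with the duality facts that we use. Call $(u,u^*)$ a
\emph{conjugate pair} for $c=c_\lambda$ if
\[
u(x)=\max_y\{-c(x,y)-u^*(y)\},\qquad u^*(y)=\max_x\{-c(x,y)-u(x)\}.
\]
Both functions are then $\lambda^{-1}$-Lipschitz. Their \emph{contact set}
$\Gamma:=\{(x,y):u(x)+u^*(y)+c(x,y)=0\}$ is compact and projects onto each
factor. The following is contained in \citet[Theorem~5.10]{Villani}.

\begin{proposition}\label{prop:dual}
For any probability measures $\mu$ and $\nu$ on $\M$, there is a conjugate pair
whose contact set carries a plan between $\mu$ and $\nu$. For any such pair, the
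optimal plans are exactly the plans carried by its contact set.
\end{proposition}

We call such a pair a \emph{pair of potentials} for $(\mu,\nu)$.

\section{Regularity, quantile functions, and quantile regions}\label{sec2}

\subsection{The regularity conditions}

Replacing $g$ with $\lambda^2g$ changes neither $\rU$ nor the optimal plans, and
reduces \eqref{cost}, up to a constant factor, to
\[
c=\log\cosh d .
\]
We use this normalization in the present subsection and in the appendices.

For $w\in T_x\M$ with $|w|<1$, called a \emph{momentum}, put
\[
v(w):=\artanh(|w|)\,w/|w|,\qquad v(0):=0,\qquad \Exp_xw:=\exp_xv(w).
\]
A geodesic of length $r$ and initial direction $\theta$ thus has momentum
$\tanh(r)\,\theta$. Let $\cD_x$ be the compact set of momenta whose geodesic is
minimizing. Let $\cN_x$ be the open set of momenta whose geodesic, endpoint
included, contains no point conjugate to $x$. Then $\cN_x$ contains the interior
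of $\cD_x$, and $\Exp_x$ is a diffeomorphism from that interior onto
$\M\setminus\Cut(x)$, with inverse $y\mapsto-\nabla_xc(x,y)$.

Let $w\in\cN_x$ and $y=\Exp_xw$. Each pair of points close to $(x,y)$ is joined
by a unique geodesic close to the given one. The $\log\cosh$ of its length is a
smooth function $\hat c$ of the pair, which equals $c$ if $w$ is interior to
$\cD_x$. Define
\[
A_x(w):=\nabla_x^2\,\hat c(x,y).
\]
The cost-sectional curvature is $-\frac32\partial_\eta^2A_x(w)(\xi,\xi)$, where
$\partial_\eta$ differentiates with respect to $w$ in the direction $\eta$. The
\emph{strong MTW condition} asks that it be positive for nonzero orthogonal $\xi$
and $\eta$. The idea of extending it beyond the cut locus, to $\cN_x$, is due to
\citet{FR}.

Our first main result is the following; see Appendix~\ref{appB} for the proof.

\begin{theorem}\label{thm:geo}
There are absolute constants $C_0$ and $C_1$ with the following property. Let
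$\lambda>0$ satisfy $\lambda\ge C_0\kappa(\M)$, and normalize as above. Then, for
every $x\in\M$,
\begin{enumerate}
\item[(i)] for all $w\in\cN_x$ and $\xi,\eta\in T_x\M$,
\begin{equation}\label{mtw}
\partial_\eta^2A_x(w)(\xi,\xi)\le-\tfrac14|\xi|^2|\eta|^2+C_1\ip\xi\eta^2;
\end{equation}
\item[(ii)] $\cN_x$ is convex and $\cD_x$ is uniformly convex: for some
$b_0=b_0(\M,\lambda)>0$, all $w_0,w_1\in\cD_x$, and all $t\in[0,1]$, the closed
ball with center $(1-t)w_0+tw_1$ and radius $b_0t(1-t)|w_1-w_0|^2$ lies in
$\cD_x$;
\item[(iii)] for every $z\in\M$, the function
$w\mapsto\exp\{C_1[c(x,\Exp_xw)-c(z,\Exp_xw)]\}$ is convex on $\cD_x$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) are strong forms, for the cost \eqref{cost}, of the curvature
and convexity assumptions of \citet{HL}. Part (iii) implies the maximum principle
of \citet{Loeper09} on all of $\M$, cut locus included.

\begin{remark}
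The mechanism behind \eqref{mtw} is as follows. Lengthening a geodesic lowers the
Hessian of the distance at its initial point, at the rate $|J'(r)|^2$, where $J$
is the relevant Jacobi field. Along any straight line of momenta, run at unit
speed, a large length $r=\artanh|w|$ has acceleration at least $\cosh^2r$. This
gives the favorable term $-|J'(r)|^2\cosh^2r$. The terms caused by variable
curvature blow up at conjugate points, but they are bounded above by the same
factor $|J'(r)|^2$, times a function that grows more slowly than $\cosh r$.
\end{remark}

\begin{remark}
For orthonormal $\xi,\eta$ spanning a plane of sectional curvature $k$ in the
original metric, the left side of \eqref{mtw} at $w=0$ equals
$-\frac23(1+k/\lambda^2)$; see Step~2 in the proof of part (i). Hence \eqref{mtw}
requires $\lambda^2>-\min k$. On locally symmetric spaces of nonpositive
curvature, $\kappa(\M)^2$ is at most an absolute multiple of $-\min k$. The
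threshold in Theorem~\ref{thm:geo} is therefore sharp on these spaces, up to the
value of $C_0$, which we have not computed.
\end{remark}

\subsection{Regularity of optimal maps}

From now on, $c=c_\lambda$ with $\lambda>0$ and $\lambda\ge C_0\kappa(\M)$, the
absolute constant $C_0$ being large enough for both of our theorems. Fix
$\sigma\in(p-1,p]$ and $\Lambda\ge1$. Writing $B(x,\rho)$ for open balls, consider
the classes of probability measures
\[
\fP^+:=\{\mu:\mu(B(x,\rho))\le\Lambda\rho^\sigma\text{ for all }x,\rho\},
\qquad
\fP^-:=\{\nu:\nu\ge\Lambda^{-1}\rU\}.
\]
They are convex and weakly compact, and we take $\Lambda$ so large that both
contain $\rU$. For suitable $\Lambda$, a law with bounded density is in $\fP^+$
with $\sigma=p$, and a law with density in $L^q$, $q>p$, is in $\fP^+$ with
$\sigma=p(1-1/q)$. Our second main result, also proved in Appendix~\ref{appB}, is
the following.

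\begin{theorem}\label{thm:reg}
\begin{enumerate}
\item[(i)] Let $\mu\in\fP^+$ and $\nu\in\fP^-$. All pairs of potentials for
$(\mu,\nu)$ have the same contact set, which is the graph of a map
$T:\M\to\M$. In particular, the optimal plan is unique. Moreover,
\[
d\big(T(x),T(x')\big)\le C\,d(x,x')^{(\sigma-p+1)/(20p)},\qquad x,x'\in\M,
\]
where $C$ depends only on $(\M,g)$, $\lambda$, $\sigma$, and $\Lambda$.
\item[(ii)] If $\mu,\nu\in\fP^+\cap\fP^-$, then $T$ is a homeomorphism of $\M$,
and $T^{-1}$ satisfies the same estimate.
\item[(iii)] If $\mu$ and $\nu$ have positive $C^\infty$ densities, then
$T(x)\notin\Cut(x)$ for every $x$, and $T$ is a $C^\infty$ diffeomorphism of
$\M$.
\end{enumerate}
\end{theorem}

Every smooth manifold carries a Riemannian metric. There is thus no topological
obstruction, among compact manifolds without boundary, to the existence of a cost
with smooth optimal maps. We do not claim that the exponent in (i) is optimal.

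The statistical consequences all pass through a stability property. Denote by
$\dBL$ the bounded Lipschitz distance between probability measures.

\begin{proposition}\label{prop:stab}
There is a nondecreasing function $\omega$ with $\omega(0+)=0$, depending only on
$(\M,g)$, $\lambda$, $\sigma$, and $\Lambda$, such that the following holds. Let
$\mu$, $\nu$, $T$ be as in Theorem~\ref{thm:reg}(i), and let $\mu',\nu'$ be
arbitrary probability measures. Then every point $(x,y)$ in the contact set of a
pair of potentials for $(\mu',\nu')$ satisfies
\[
d\big(y,T(x)\big)\le\omega\big(\dBL(\mu,\mu')+\dBL(\nu,\nu')\big).
\]
\end{proposition}

\subsection{Quantile functions, regions, and contours}

\begin{definition}
The \emph{distribution function} $\Fb$ of $\rP\in\fP^+$ is the map of
Theorem~\ref{thm:reg} from $\rP$ to $\rU$. The \emph{quantile function} $\Qb$ of
$\rP\in\fP^-$ is the map of Theorem~\ref{thm:reg} from $\rU$ to $\rP$.
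\end{definition}

Both are defined at every point and are H\"older continuous. They differ, in
general, from the maps based on $d^2/2$.

As in \citet{HL}, quantile regions are the images under $\Qb$ of reference
regions. Tubes provide such regions on any manifold. Let $\M_0$ be a nonempty
closed set of volume zero, such as a pole or an equator. The level sets of
$d(\cdot,\M_0)$ have volume zero, since its gradient has norm one almost
everywhere. For each $\tau\in[0,1]$, there is thus a unique $\rho_\tau$ in the
range of $d(\cdot,\M_0)$ such that
$\mathbb C^{\rU}(\tau):=\{d(\cdot,\M_0)\le\rho_\tau\}$ has $\rU$-probability
$\tau$. Put $\mathcal C^{\rU}(\tau):=\{d(\cdot,\M_0)=\rho_\tau\}$. The
\emph{quantile region} and \emph{contour} of order $\tau$ of $\rP$ are
\[
\mathbb C^{\rP}(\tau):=\Qb\big(\mathbb C^{\rU}(\tau)\big),\qquad
\mathcal C^{\rP}(\tau):=\Qb\big(\mathcal C^{\rU}(\tau)\big).
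\]

\begin{proposition}\label{prop:pop}
Let $\rP\in\fP^+\cap\fP^-$. Then
\begin{enumerate}
\item[(i)] $\Qb=\Fb^{-1}$ is a bi-H\"older homeomorphism, isotopic to the
identity; it is a $C^\infty$ diffeomorphism if $\rP$ has a positive $C^\infty$
density;
\item[(ii)] the regions $\mathbb C^{\rP}(\tau)$ are closed and nested, with
$\rP$-probability $\tau$, and a single isotopy of $\M$ carries all reference
regions and contours to those of $\rP$;
\item[(iii)] for any isometry $\phi$ of $\M$, the quantile function of
$\phi\#\rP$ is $\phi\circ\Qb\circ\phi^{-1}$.
\end{enumerate}
\end{proposition}

See Appendix~\ref{appB} for the proofs of Propositions~\ref{prop:stab}
and~\ref{prop:pop}.

\section{Empirical distribution functions and ranks}\label{sec3}

Let $Y_1,Y_2,\dots$ be i.i.d.\ with law $\rP$. For each $n$, let
$\mathfrak G\n$ be a deterministic grid of $n$ distinct points, and assume that
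the uniform law $\rU\n$ on $\mathfrak G\n$ converges weakly to $\rU$. Choose a
labeling $G_1\n,\dots,G_n\n$ of the grid that minimizes $\sum_ic(Y_i,G_i\n)$. The
empirical distribution and quantile functions are $\Fb\n(Y_i):=G_i\n$ and
$\Qb\n(G_i\n):=Y_i$. The \emph{rank} of $Y_i$ is that of $d(G_i\n,\M_0)$ among
the distances from the gridpoints to $\M_0$.

\begin{proposition}\label{prop:GC}
\begin{enumerate}
\item[(i)] (Glivenko--Cantelli.) For every $\delta>0$, as $n_0\to\infty$,
\begin{align*}
\sup_{\rP\in\fP^+}\Pr\Big\{\sup_{n\ge n_0}\max_{i\le n}
d\big(\Fb\n(Y_i),\Fb(Y_i)\big)>\delta\Big\}&\to0,\\
\sup_{\rP\in\fP^-}\Pr\Big\{\sup_{n\ge n_0}\max_{G\in\mathfrak G\n}
d\big(\Qb\n(G),\Qb(G)\big)>\delta\Big\}&\to0.
\end{align*}
\item[(ii)] (Distribution-freeness.) If $\rP$ is absolutely continuous, the
optimal labeling is almost surely unique. It is uniformly distributed over the
$n!$ labelings of the grid and independent of the unordered sample. In
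particular, the law of the ranks does not depend on $\rP$.
\end{enumerate}
\end{proposition}

Part (ii) follows the familiar argument of \citet{HdBCM}; it shows that nothing
is lost by changing the cost. The proof is in Appendix~\ref{appB}.

\section{Quantile regression}\label{sec4}

Let $(X_j,Y_j)$, $j\le n$, be i.i.d.\ copies of $(X,Y)$, where $X$ takes values
in a Polish space and $Y$ in $\M$. Assume that the conditional laws $\rP_x$ of
$Y$ given $X=x$ belong to $\fP^-$, and let $\Qb(\cdot\,|\,x)$ be their quantile
functions. Following \citet{HL}, estimate $\rP_x$ by
$\rP_x\n:=\sum_j\pi_j\n(x)\delta_{Y_j}$, with probability weights $\pi_j\n(x)$
that depend on the covariates. Compute an optimal plan between $\rU^{(N)}$ and
$\rP_x\n$. For $G\in\mathfrak G^{(N)}$, let $\Qb^{(N,n)}(G\,|\,x)$ be any
observation that receives mass from $G$.

\begin{proposition}\label{prop:QR}
\begin{enumerate}
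\item[(i)] If $x\mapsto\rP_x$ is weakly continuous, then
$(x,z)\mapsto\Qb(z\,|\,x)$ is continuous.
\item[(ii)] If $\dBL(\rP_x\n,\rP_x)\to0$ in probability, then, as
$n,N\to\infty$,
\[
\max_{G\in\mathfrak G^{(N)}}d\big(\Qb^{(N,n)}(G\,|\,x),\Qb(G\,|\,x)\big)\to0
\quad\text{in probability}.
\]
Moreover, for each $\tau\in(0,1]$, the image of
$\mathfrak G^{(N)}\cap\mathbb C^{\rU}(\tau)$ under $\Qb^{(N,n)}(\cdot\,|\,x)$
converges in probability, in Hausdorff distance, to $\mathbb C^{\rP_x}(\tau)$.
\end{enumerate}
\end{proposition}

In (ii), $x$ may be random. By \citet[Proposition~4.1]{HL}, the hypothesis holds
at $x=X$ for weights that are consistent in the sense of \citet{Stone}. See
Appendix~\ref{appB} for the proof.

\appendix

\section{Jacobi fields and the index form}\label{appA}

In both appendices $c=\log\cosh d$. With $\eps:=1/C_0\le1/8$, the hypothesis on
$\lambda$ becomes
\begin{equation}\label{small}
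\|\nabla^kR\|\le\eps^{k+2},\qquad k=0,1,2.
\end{equation}
For the standard facts recalled here, see \citet{Petersen}.

For $v\in T_x\M$, let $\gamma_v(s):=\exp_x(sv)$, and identify the tangent spaces
along $\gamma_v$ with $T_x\M$ by parallel transport. The symmetric operator
$K_v(s):=R(\cdot,\gamma_v')\gamma_v'$ satisfies $K_{av}(s)=a^2K_v(as)$. Jacobi
fields solve $J''+K_vJ=0$. The \emph{index form} and its first Dirichlet
eigenvalue are
\[
I_v(V):=\int_0^1\big(|V'|^2-\ip{K_vV}V\big)\,ds,\qquad
e(x,v):=\min\big\{I_v(V):V(0)=V(1)=0,\ \|V\|_{L^2}=1\big\}.
\]
The function $e$ is continuous and satisfies $e(x,v)\ge\pi^2-\eps^2|v|^2$.
Moreover, $w\in\cN_x$ if and only if $e(x,v(w))>0$. A point $y$ lies outside
$\Cut(x)$ if and only if there is a single minimizing geodesic from $x$ to $y$
and its momentum is in $\cN_x$.

Reversing geodesics defines a smooth involution $\iota(x,w)=(y,q)$ of the open
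unit ball bundle: $y=\Exp_xw$, and $q\in T_y\M$ is the momentum of the reversed
geodesic. It preserves the bundles $\cN$ and $\cD$ with fibers $\cN_x$ and
$\cD_x$. On $\cN$, we have $\nabla_x\hat c=-w$ and $\nabla_y\hat c=-q$.

If $e(x,v)>0$, the Hessian at $x$ of half the squared length of nearby geodesics
ending at $\gamma_v(1)$ is
\[
H_v(\xi,\xi)=\min\{I_v(V):V(0)=\xi,\ V(1)=0\}.
\]
The minimizer is the Jacobi field with these boundary values. It satisfies
$J'(0)=-H_v\xi$, and $H_vv=v$. For $v=r\theta$ with $|\theta|=1$, and
$\zeta\perp\theta$, the Hessian of the length itself is
\begin{equation}\label{S}
S_{r,\theta}(\zeta):=\frac{H_v(\zeta,\zeta)}r
=\min_{V(0)=\zeta,\ V(r)=0}\int_0^r\big(|V'|^2-\ip{K_\theta V}V\big)\,ds
\le\coth(r)|\zeta|^2 .
\end{equation}
The competitors $V$ need not be orthogonal to $\theta$. By the chain rule, for
$w=\tanh(r)\,\theta$,
\begin{equation}\label{A}
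A_x(w)(\xi,\xi)=(1-|w|^2)\ip\xi\theta^2+|w|\,S_{r,\theta}(\zeta),
\qquad\zeta:=\xi-\ip\xi\theta\theta .
\end{equation}
In particular, $A_x(w)\le\Id$.

The next two lemmas adapt known devices to our cost; see \citet{CMS} and
\citet{Calabi}, respectively.

\begin{lemma}\label{lem:blow}
If $(x_k,w_k)\in\cN$ converges to $(x,w)\notin\cN$ with $|w|<1$, then
$\tr A_{x_k}(w_k)\to-\infty$.
\end{lemma}

\begin{proof}
Otherwise, as $A\le\Id$, a subsequence of $A_{x_k}(w_k)$ converges, and so
$H_{v(w_k)}$ converges to some $H$. Every Jacobi field along $\gamma_{v(w)}$ with
$J'(0)=-HJ(0)$ then vanishes at $1$. These fields form a space of dimension $p$,
so they are all the Jacobi fields that vanish at $1$. Only the zero field among
them vanishes at $0$. This contradicts $e(x,v(w))=0$.
\end{proof}

\begin{lemma}\label{lem:calabi}
Let $q\in\cD_y$, $z=\Exp_yq$, and $\delta>0$. There exist $q'\in\cN_y$ with
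$|q'-q|\le\delta$, and a smooth function $\bar c\ge c(z,\cdot)$ near $y$, such
that
\[
\bar c(y)=c(z,y),\qquad\nabla\bar c(y)=-q,\qquad
\nabla^2\bar c(y)\le A_y(q')+\delta\,\Id .
\]
\end{lemma}

\begin{proof}
If $q=0$, take $q'=0$ and $\bar c=c(z,\cdot)$. Otherwise write
$q=\tanh(r)\,\theta$, let $0<r'<r$, and set $q':=\tanh(r')\,\theta$ and
$\bar c:=\log\cosh\big(r-r'+d(\Exp_yq',\cdot)\big)$. By \eqref{S} and \eqref{A},
$\nabla^2\bar c(y)-A_y(q')\le(\tanh r-\tanh r')\coth(r')\,\Id$. Take $r'$ close
to $r$.
\end{proof}

Since $c$ is symmetric, Lemma~\ref{lem:calabi} has the following consequence for
a conjugate pair with contact set $\Gamma$: if $u$ is differentiable at $x$, then
\begin{equation}\label{twist}
w\in\cD_x\text{ and }(x,\Exp_xw)\in\Gamma\quad\Longrightarrow\quad w=\nabla u(x).
\end{equation}
The same holds for $u^*$.

\section{Proofs}\label{appB}

When a geodesic of length $r$ is under consideration, $E$ denotes a quantity of
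the form
\[
E=C(1+r)^Ce^{C\eps r},
\]
with an absolute constant $C\ge1$ that may change from line to line. Only
finitely many such constants occur. We may therefore fix an absolute $r_0\ge17$
such that, for all sufficiently small $\eps$, each occurrence satisfies
\begin{equation}\label{E}
E<\cosh r\qquad\text{for }r\ge r_0 .
\end{equation}
We take $\eps$ small in terms of $r_0$, and in particular $\pi/\eps\ge r_0$.
Primes denote derivatives along geodesics, and dots derivatives in $t$.

\begin{lemma}\label{lem:gron}
Let $\gamma_t:[0,1]\to\M$ be a smooth family of geodesics, with $\gamma_0$ of
length $r$. Let $K_t(s)$ be the matrix of $R(\cdot,\gamma_t')\gamma_t'$ in a
smooth family of orthonormal frames $P_t(s)$ that are parallel in $s$. Assume that
\begin{enumerate}
\item[(a)] for some $s_0\in\{0,1\}$, the point $\gamma_t(s_0)$ is fixed, and the
first two $t$-derivatives of $\gamma_t'(s_0)$ at $t=0$ are bounded by $E$;
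\item[(b)] $\nabla_tP=\nabla_t^2P=0$ at $(t,s)=(0,0)$.
\end{enumerate}
Then $|K|+|\dot K|+|\ddot K|\le\eps^2E$ on $[0,1]$ at $t=0$, in operator norm.
\end{lemma}

\begin{proof}
We have $|K_0|\le\eps^2r^2$. Gronwall's inequality, applied to
$(1+\eps r)|Z|+|Z'|$, shows that any solution of $Z''+K_0Z=F$ satisfies
\begin{equation}\label{gron}
|Z|+|Z'|\le E\big(|Z(s_0)|+|Z'(s_0)|+\sup|F|\big).
\end{equation}
The field $X:=\partial_t\gamma$ is a Jacobi field with $X(s_0)=0$ and
$X'=\nabla_t\gamma'$. Hence $|X|+|X'|\le E$. Differentiating the Jacobi equation
in $t$ shows that $Z=\nabla_tX$ solves $Z''+K_0Z=F$. Here $F$ is a fixed sum of
terms in which $\nabla R$ is evaluated on $X,X,\gamma',\gamma'$, or $R$ on
$X,X',\gamma'$. Also, $Z(s_0)=0$, and $Z'$ differs from $\nabla_t^2\gamma'$ by
$R(\gamma',X)X$. Hence $|\nabla_tX|+|\nabla_t^2\gamma'|\le E$. Integrating
$(\nabla_tP)'=R(\gamma',X)P$ and its $t$-derivative from $s=0$ gives
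$|\nabla_tP|+|\nabla_t^2P|\le E$. Finally, each term of $\dot K$ and $\ddot K$ is
one of $R$, $\nabla R$, $\nabla^2R$, evaluated on vectors bounded by $E$. Now
apply \eqref{small}.
\end{proof}

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:geo}(i).}
Let $|\xi|=|\eta|=1$, $\alpha:=\ip\xi\eta$, and $r:=\artanh|w|$.

\smallskip\noindent\emph{Step 1: long geodesics, $r\ge r_0$.}
Write $w+t\eta=\rho_t\theta_t$, with $|\theta_t|=1$ and $\rho_t=\tanh r(t)$. Put
\[
\zeta_t:=\xi-\ip\xi{\theta_t}\theta_t,\qquad
\Sigma_t:=S_{r(t),\theta_t}(\zeta_t),\qquad a_t:=\ip\xi{w+t\eta}.
\]
We omit $t$ when $t=0$. By \eqref{A},
\begin{equation}\label{split}
A_x(w+t\eta)(\xi,\xi)=a_t^2(\rho_t^{-2}-1)+\rho_t\Sigma_t .
\end{equation}
We have $\rho^2\ge3/4$, $\dot\rho=\ip\eta\theta$, and
$\rho\ddot\rho=1-\dot\rho^2$. Moreover,
$|\dot\zeta|^2\le|\dot\theta|^2\le4/3$, and $|\ddot\theta|+|\ddot\zeta|$ is
bounded by an absolute constant. Since $\dot r=\dot\rho\cosh^2r$,
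\begin{equation}\label{acc}
\rho\ddot r=(1-\dot\rho^2)\cosh^2r+2\rho^2\dot r^2\ge\cosh^2r+\dot r^2 .
\end{equation}

Let $J$ solve $J''+K_\theta J=0$ with $J(0)=\zeta$ and $J(r)=0$, and continue it
beyond $r$. Set
\[
m:=|J'(r)|.
\]
This number is unbounded near conjugate points, and we keep track of it
throughout. By \eqref{gron}, rescaled, $|J|+|J'|\le Em$ on $[0,r]$. In
particular, $|\zeta|\le Em$ and $|\Sigma|=|\ip{J'(0)}\zeta|\le Em^2$.

The first term of \eqref{split} has second derivative
\[
2\alpha^2(\rho^{-2}-1)-8a\alpha\dot\rho\,\rho^{-3}+a^2(8\dot\rho^2-2)\rho^{-4}.
\]
Here $a^2=\rho^2(1-|\zeta|^2)$. Also $|\dot\rho|\le|\alpha|+|\zeta|$, because the
component of $\theta$ orthogonal to $\xi$ has norm $|\zeta|$. So this second
derivative is at most
\begin{equation}\label{first}
-2+C\alpha^2+C|\zeta|^2\le-2+C\alpha^2+Em^2,
\end{equation}
with $C$ absolute.

For the second term, we use a competitor in \eqref{S} that differs from $J$ only
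near the endpoints. With $\chi(s):=\max(1-s/8,0)$, let
\[
V_t:=J+Z_t,\qquad
Z_t(s):=\chi(s)(\zeta_t-\zeta)-\chi\big(r(t)-s\big)J(r(t)),\qquad0\le s\le r(t).
\]
For small $t$, the two pieces of $Z_t$ have disjoint supports, $V_t(0)=\zeta_t$,
and $V_t(r(t))=0$. Integrating by parts with the equation for $J$ gives
\begin{align*}
\Sigma_t\le{}&\Sigma-2\ip{J'(0)}{\zeta_t-\zeta}-\ip{J'}J\big(r(t)\big)\\
&+\int_0^{r(t)}\big(|Z_t'|^2-\ip{K_\theta Z_t}{Z_t}\big)\,ds
-\int_0^{r(t)}\ip{(K_{\theta_t}-K_\theta)V_t}{V_t}\,ds,
\end{align*}
with equality at $t=0$. We expand the last three terms. Since $J(r)=J''(r)=0$,
\[
\ip{J'}J\big(r(t)\big)=m^2\big(r(t)-r\big)+o(t^2).
\]
The first integral is at most
\[
\big(\tfrac18+\tfrac83\eps^2\big)\big(|\zeta_t-\zeta|^2+|J(r(t))|^2\big)
\le\tfrac14t^2\big(|\dot\zeta|^2+m^2\dot r^2\big)+o(t^2).
\]
By Lemma~\ref{lem:gron}, applied to $\gamma_{r\theta_t}$, the first two
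$t$-derivatives of $K_{\theta_t}$ are bounded by $E$ on $[0,r]$. Also
$\sup|Z_t|\le|t|(|\dot\zeta|+m|\dot r|)+o(t)$, and $V_t=O(t)$ between $r$ and
$r(t)$. The second integral therefore differs from
$t\int_0^r\ip{\dot KJ}J\,ds$ by at most $Et^2(m+m^2+m^2|\dot r|)+o(t^2)$.

The smooth function $\Sigma_t$ lies below this expansion and agrees with it at
$t=0$. The first-order terms must then coincide, and the second-order terms are
ordered. This gives
\begin{align*}
|\dot\Sigma|&\le m^2|\dot r|+E(m+m^2),\\
\ddot\Sigma&\le-m^2\ddot r+\tfrac12\big(|\dot\zeta|^2+m^2\dot r^2\big)
+E\big(m+m^2+m^2|\dot r|\big).
\end{align*}
Insert these bounds in $\rho\ddot\Sigma+2\dot\rho\dot\Sigma+\ddot\rho\Sigma$, use
\eqref{acc}, and add \eqref{first}. We obtain
\[
\partial_\eta^2A_x(w)(\xi,\xi)\le-\tfrac43+C\alpha^2
-m^2\big(\cosh^2r+\tfrac12\dot r^2\big)+E\big(m+m^2+m^2|\dot r|\big).
\]
Now $Em\le\frac13+E^2m^2$ and $Em^2|\dot r|\le\frac12m^2\dot r^2+E^2m^2$. With a
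new $E$, the right side is thus at most
\[
-1+C\alpha^2-m^2(\cosh^2r-E).
\]
By \eqref{E}, this is at most $-1+C\alpha^2$.

\smallskip\noindent\emph{Step 2: short geodesics, $r\le r_0$.}
With $a=\ip\xi w$ and $v=v(w)$, formula \eqref{A} reads
\[
A_x(w)(\xi,\xi)=A^0(w)+\frac{\tanh|v|}{|v|}(H_v-\Id)(\xi,\xi),\qquad
A^0(w):=1-a^2-f(|w|^2)(|w|^2-a^2),
\]
where $\rho^2f(\rho^2)=1-\rho/\artanh\rho$. A theorem of \citet{Kaluza} states
that, if $k_0=1$ and $(k_j)$ is positive and log-convex, then $1-1/\sum_jk_jz^j$
has nonnegative Taylor coefficients. Taking $k_j=1/(2j+1)$, we see that $f$ has
nonnegative coefficients; also $f(0)=1/3$.

Write $w=a\xi+w^\perp$. For fixed $a$, the function
$f(a^2+|w^\perp|^2)|w^\perp|^2$ is a power series in $|w^\perp|^2$ with
nonnegative coefficients, and the coefficient of $|w^\perp|^2$ is at least $1/3$.
So the Hessian of $A^0$ is at most $-\frac23\Id$ on $\xi^\perp$. On
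$\{|w|\le\tanh r_0\}$, its norm is bounded in terms of $r_0$ alone. By Young's
inequality,
\[
\partial_\eta^2A^0\le-\tfrac12+C(r_0)\alpha^2 .
\]

Next, $H_v=-\mathbf J'(0)\mathbf J(0)^{-1}$, where the matrix $\mathbf J$ solves
$\mathbf J''+K_v\mathbf J=0$, $\mathbf J(1)=0$, $\mathbf J'(1)=-\Id$. By Picard
iteration, this is an analytic function of $K_v\in C^0([0,1])$ near zero, with
bounds independent of $p$, and it equals $\Id$ at zero. Lemma~\ref{lem:gron} thus
bounds the $C^2$ norm of $v\mapsto H_v-\Id$ on $\{|v|\le r_0\}$ by
$C(r_0)\eps^2$. For small $\eps$, the corresponding term changes
$\partial_\eta^2A_x(w)(\xi,\xi)$ by at most $1/4$. This proves \eqref{mtw}.
Finally, the expansion $H_v=\Id-\frac13R(\cdot,v)v+O(|v|^3)$ gives the value at
$w=0$ stated in Section~\ref{sec2}.\qed

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:geo}(ii) and (iii).}
We first show that $\cN_x$ is convex. Summing \eqref{mtw} over an orthonormal
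basis of vectors $\xi$ shows that
\[
\Psi(w):=-\tr A_x(w)+C_1|w|^2+(1-|w|^2)^{-1}
\]
has nonnegative Hessian on $\cN_x$. By Lemma~\ref{lem:blow} and $A\le\Id$, its
sublevel sets are compact. On any segment contained in $\cN_x$, $\Psi$ is at most
the larger of its values at the endpoints. The set of pairs joined by a segment
in $\cN_x$ is therefore closed, as well as open and nonempty, in
$\cN_x\times\cN_x$. Since $\cN_x$ is star-shaped, hence connected, it is convex.

The next lemma follows the method of \citet{KM}, as extended across the cut locus
by \citet{LV} and \citet{FR}. For a continuous function $G$ of one variable, say
that $\ddot G(t)\ge k$ \emph{in the barrier sense} if, for every $\delta>0$, some
smooth function touches $G$ from below at $t$ and has second derivative at least
$k-\delta$ there. If this holds throughout an interval with constant $k$, then
$G-kt^2/2$ is convex on that interval.

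\begin{lemma}\label{lem:conv}
Let $x,z\in\M$ and $h(w):=\log\cosh|v(w)|-c(z,\Exp_xw)$. Let $w_t$ be an affine
path in $\cN_x$. Put $(y_t,\bar q_t):=\iota(x,w_t)$, and let $q_t\in\cD_{y_t}$ be
any momentum with $\Exp_{y_t}q_t=z$. Then $G(t):=e^{C_1h(w_t)}$ satisfies, in the
barrier sense,
\[
\ddot G\ge\tfrac18C_1G\,|q_t-\bar q_t|^2\,|\dot y_t|^2 .
\]
\end{lemma}

\begin{proof}
Work at $t=0$, omit the index, and put $\xi:=\dot y$. Let $\ddot y$ be the
covariant acceleration. For $\eta\in T_y\M$ and small $a$, let
$x_a:=\Exp_y(\bar q+a\eta)$. With $\hat c$ the branch determined by $w$,
\[
\partial_t^2\,\hat c(x_a,y_t)\big|_{t=0}
=A_y(\bar q+a\eta)(\xi,\xi)-\ip{\bar q+a\eta}{\ddot y}.
\]
On the other hand, at $a=0$ the derivative
$\partial_a\hat c(x_a,y_t)=-\ip{w_t}{\partial_ax_a}$ is affine in $t$.
Differentiating the last display in $a$ therefore gives
\begin{equation}\label{accy}
\ip\eta{\ddot y}=\partial_\eta A_y(\bar q)(\xi,\xi).
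\end{equation}
Take $\bar c$ and $q'$ from Lemma~\ref{lem:calabi}. The function
$k(t):=\hat c(x,y_t)-\bar c(y_t)$ touches $h(w_t)$ from below at $0$, and
$\dot k=\ip{q-\bar q}\xi$. By \eqref{accy}, as $\delta\to0$,
\[
\ddot k\ge\big[A_y(\bar q)+\partial_{q'-\bar q}A_y(\bar q)-A_y(q')\big](\xi,\xi)-o(1).
\]
The segment $[\bar q,q']$ lies in the convex set $\cN_y$. Taylor's formula and
\eqref{mtw} yield
\[
\ddot k\ge\tfrac18|q-\bar q|^2|\xi|^2-\tfrac12C_1\dot k^2-o(1).
\]
The second derivative of $e^{C_1k}$ is $C_1e^{C_1k}(\ddot k+C_1\dot k^2)$, and
the lemma follows.
\end{proof}

Thus $e^{C_1h}$ is convex on $\cN_x$. For $z=x$, we have $h\ge0$, with equality
exactly on $\cD_x\cap\cN_x$. This set is therefore convex, and so is its closure
$\cD_x$. Part (iii) follows by continuity.

To obtain uniform convexity, double $C_0$, so that what has been proved applies to
$\lambda/2$ as well. The set
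\[
\{\tanh(r/2)\,\theta:\ |\theta|=1,\ d(x,\exp_x(r\theta))=r\}
\]
is then a convex body. It contains a ball about the origin whose radius does not
depend on $x$. Its gauge $j$ is thus convex, and Lipschitz uniformly in $x$. For
$w=\tanh(r)\,\theta$, we have $\tanh(r/2)\,\theta=w/(1+\sqrt{1-|w|^2})$. Hence
\[
\cD_x=\{w:|w|<1,\ \Xi(w)\le0\},\qquad\Xi(w):=j(w)-1-\sqrt{1-|w|^2}.
\]
The function $\Xi-|w|^2/2$ is convex. For $w_0,w_1\in\cD_x$, it follows that
\[
\Xi\big((1-t)w_0+tw_1\big)\le-\tfrac12t(1-t)|w_1-w_0|^2 .
\]
Since $\cD_x\subset\{|w|\le\tanh D\}$ and $\Xi$ is uniformly Lipschitz on
$\{|w|\le\tanh(D+1)\}$, part (ii) follows.\qed

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:reg}(i) and (ii).}
We adapt the tube argument of \citet{Loeper09}. Uniform convexity will keep the
tube at a controlled distance from conjugate points. In this proof, $C$ and $b$
denote large and small positive constants, respectively, that depend only on
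$(\M,g)$, $\sigma$, and $\Lambda$.

\smallskip\noindent\emph{Step 1. If the closed ball of radius $\tau>0$ about $w$
lies in $\cD_x$, then all singular values of $D_w\Exp_x$ are at least $b\tau$.}
Write $w=\tanh(r)\,\theta$ and $y=\Exp_xw$. The claim is clear if $r$ is less
than half the injectivity radius, so assume otherwise. The geodesic is minimizing
up to $z:=\exp_x((r+\tau)\theta)$. Hence $d(x,\cdot)+d(z,\cdot)$ is smooth near
$y$ and has a minimum there. By \eqref{S}, the Hessian of $d(x,\cdot)$ at $y$
lies between $-\coth(\tau)\,\Id$ and $\coth(r)\,\Id$. A normal Jacobi field with
$J(0)=0$, parametrized by arclength, thus satisfies $|J'(r)|\le C|J(r)|/\tau$. By
\eqref{gron}, $|J'(0)|\le C|J(r)|/\tau$. This bounds the singular values of
$D\exp_x$ from below, and those of $D_wv$ are at least $1$.

\smallskip\noindent\emph{Step 2: the H\"older estimate.}
Let $(u,u^*)$ be a pair of potentials with contact set $\Gamma$. Take
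$(x_0,y_0),(x_1,y_1)\in\Gamma$, and $\delta\in(0,D]$ with
$\delta\ge d(x_0,x_1)$. Choose $w_i\in\cD_{x_0}$ with $\Exp_{x_0}w_i=y_i$. Put
$w_t:=(1-t)w_0+tw_1$ and $L:=|w_1-w_0|\le2$. Then $d(y_0,y_1)\le CL$, and we may
assume that $L>0$.

Let $\mathcal T$ be the closed neighborhood of $\{w_t:1/4\le t\le3/4\}$ of radius
\[
\varrho:=b\,\delta^{1/2}L^5 .
\]
If this $b$ is small, Theorem~\ref{thm:geo}(ii) shows that each point of
$\mathcal T$ is the center of a ball of radius $b_0L^2/16$ contained in
$\cD_{x_0}$. So $\Exp_{x_0}$ is injective on $\mathcal T$, with singular values
at least $bL^2$. Consequently,
\begin{equation}\label{lower}
\nu(\Exp_{x_0}\mathcal T)\ge b\,L^{2p}\,L\varrho^{p-1}
\ge b\,L^{7p-4}\delta^{(p-1)/2}.
\end{equation}

Let $(z,\Exp_{x_0}\tilde w)\in\Gamma$ with $\tilde w\in\mathcal T$, and put
$\rho:=d(z,x_0)$. We shall bound $\rho$. On $\cD_{x_0}$, define
\[
\mathcal H(w):=u(x_0)-u(z)+c(x_0,\Exp_{x_0}w)-c(z,\Exp_{x_0}w),\qquad
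\mathcal G:=e^{C_1\mathcal H}-1 .
\]
With $y=\Exp_{x_0}w$, we have $\mathcal H(w)\le u(x_0)+u^*(y)+c(x_0,y)$. Equality
holds at $w=\tilde w$, and the right side is nonnegative. Since $u$ and
$c(\cdot,y)$ are $1$-Lipschitz, it follows that
\[
\mathcal G(\tilde w)\ge0,\qquad
\max\{\mathcal G(w_0),\mathcal G(w_1)\}\le C\delta,\qquad|\mathcal G|\le C\rho .
\]
The function $\mathcal G$ is convex, so the last bound gives
$|\nabla\mathcal G|\le C\rho/L^2$ almost everywhere on $\mathcal T$.

Now apply Lemma~\ref{lem:conv} with $x=x_0$, for $1/4\le t\le3/4$. Step~1 gives
$|\dot y_t|\ge bL^3$. Also $|q_t-\bar q_t|\ge b\rho$, because $\Exp_{y_t}$ sends
these two momenta to $z$ and $x_0$ and is uniformly Lipschitz on
$\{|q|\le\tanh D\}$. The convex function $t\mapsto\mathcal G(w_t)$ thus has second
derivative at least $b\rho^2L^6$ on $[1/4,3/4]$, in the barrier sense. On that
interval, therefore, $\mathcal G(w_t)\le C\delta-b\rho^2L^6$. Hence
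\[
0\le\mathcal G(\tilde w)\le C\delta-b\rho^2L^6+C\rho\varrho L^{-2}
\le C\delta-b(\rho L^3)^2+C\delta^{1/2}\rho L^3,
\]
and so $\rho\le C\delta^{1/2}L^{-3}$.

An optimal plan is carried by $\Gamma$. All the mass it delivers to
$\Exp_{x_0}\mathcal T$ thus comes from a ball of radius $C\delta^{1/2}L^{-3}$.
Comparing the $\mu$-measure of this ball with \eqref{lower}, we get
\[
L^{7p-4+3\sigma}\le C\delta^{(\sigma-p+1)/2}.
\]
Since $L\le2$ and $7p-4+3\sigma\le10p$, we conclude that
$d(y_0,y_1)\le C\delta^{(\sigma-p+1)/(20p)}$. Letting $\delta$ decrease to
$d(x_0,x_1)$ shows that $\Gamma$ is the graph of a map with the stated modulus of
continuity.

\smallskip\noindent\emph{Step 3: uniqueness and inversion.}
Let $(\tilde u,\tilde u^*)$ be another pair of potentials. The support of an
optimal plan lies in both contact sets, and its second projection is
$\operatorname{supp}\nu=\M$. By \eqref{twist}, applied to $u^*$ and $\tilde u^*$,
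these two Lipschitz functions have the same gradient almost everywhere. They thus
differ by a constant, and the contact sets coincide. This proves (i). Part (ii)
follows by exchanging $\mu$ and $\nu$.\qed

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:reg}(iii).}
We use the continuity method, as in \citet{DG} and \citet{GY}. The latter authors
exclude conjugate points on nearly spherical manifolds by bounding the Jacobian
of the exponential map from below. We work instead with the eigenvalue $e$.

Let $f_1,f_2$ be smooth positive probability densities. Call a conjugate pair
\emph{regular} for $(f_1,f_2)$ if $u$ is smooth and the contact set is the graph
of a diffeomorphism $T$ that pushes $f_1$ to $f_2$, with $T(x)\notin\Cut(x)$ for
all $x$. In that case $u^*$ is smooth, and
$\iota(x,\nabla u(x))=(T(x),\nabla u^*(T(x)))$. Put
\[
W:=\nabla^2u+A_x(\nabla u).
\]
Since $u+c(\cdot,T(x))$ is minimal at $x$, we have $W\ge0$. Differentiating
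$\nabla u(x)=-\nabla_xc(x,T(x))$ gives
\begin{equation}\label{WB}
W=B\,DT,\qquad B:=-D_y\nabla_xc=(D_w\Exp_x)^{-1}.
\end{equation}
Hence $W>0$. In particular $\nabla^2u\ge-\Id$, and likewise
$\nabla^2u^*\ge-\Id$. The Jacobian equation reads
\begin{equation}\label{MA}
\log\det W=\beta(x,\nabla u),\qquad
\beta(x,w):=\log\frac{f_1(x)}{f_2(\Exp_xw)\,|\det D_w\Exp_x|}.
\end{equation}

Both $A$ and $\beta$ are singular at conjugate points. The following identity is
useful because its right side involves neither. Write
$\dv_fZ:=f^{-1}\dv(fZ)$.

\begin{lemma}\label{lem:div}
Let $(u,u^*)$ be regular. Let $\psi$ be smooth on an open subset of the unit ball
bundle, and put $\psi^*:=\psi\circ\iota$ and $\hat\psi(x):=\psi(x,\nabla u(x))$.
Then, wherever $\hat\psi$ is defined,
\[
\dv_{f_1}\big(W^{-1}\nabla\hat\psi\big)
=\dv_{f_1}\big(\nabla_w\psi(\cdot,\nabla u)\big)
+\dv_{f_2}\big(\nabla_q\psi^*(\cdot,\nabla u^*)\big)\circ T .
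\]
\end{lemma}

\begin{proof}
Near the graph of $T$, let $w=-\nabla_xc(x,y)$ and $q=-\nabla_yc(x,y)$, so that
$D_yw=B$ and $D_xq=B^\top$. The function $\Phi(x,y):=\psi(x,w)=\psi^*(y,q)$ has
$\nabla_x\Phi=B\nabla_q\psi^*$ and $\nabla_y\Phi=B^\top\nabla_w\psi$. By
\eqref{WB} and the symmetry of $W$,
\[
\nabla\hat\psi=\nabla_x\Phi+DT^\top\nabla_y\Phi
=W\big(DT^{-1}\nabla_q\psi^*+\nabla_w\psi\big).
\]
Since $T$ pushes $f_1$ to $f_2$, any vector field $Z$ satisfies
$\dv_{f_1}(DT^{-1}Z\circ T)=(\dv_{f_2}Z)\circ T$. The identity follows.
\end{proof}

Let $f_1$ and $f_2$ now be the densities of $\mu$ and $\nu$, and let
$f^t:=(1-t)f_1+tf_2$. Let $\mathcal R$ be the set of $t\in[0,1]$ for which
$(f_1,f^t)$ admits a regular pair. It contains $0$, with $u=u^*=0$. By
Proposition~\ref{prop:dual}, it suffices to show that $\mathcal R$ is closed and
open.

\smallskip\noindent\emph{Step 1. The points $(x,\nabla u(x))$, for all these
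regular pairs, stay in a compact subset of $\cN$.}
Suppose not. There are then regular $u_k$ such that the minimum of
$x\mapsto e(x,v(\nabla u_k(x)))$ tends to $0$. Let $x_k$ be a minimum point and
$w_k:=\nabla u_k(x_k)$. As $|w_k|\le\tanh D$, we may assume that
$(x_k,w_k)\to(x,w)$, where $v:=v(w)=r\theta$ satisfies $e(x,v)=0$. Then
$r\ge\pi/\eps\ge r_0$. Put $(y,q):=\iota(x,w)$.

Identify the tangent spaces near $x$ with $\mathbb R^p$ through an orthonormal
frame that is parallel along the geodesics issuing from $x$. Let
$V_k:[0,1]\to\mathbb R^p$ be normalized eigenfunctions for $e(x_k,v(w_k))$. They
are bounded in $C^2$. Along a subsequence, they converge in $C^1$ to a Jacobi
field $V$ along $\gamma_v$ with $V(0)=V(1)=0$ and $\|V\|_{L^2}=1$. By
\eqref{gron}, both $|V'(0)|$ and $|V'(1)|$ are at least $1/E$. Near $(x,w)$,
define
\[
\varphi_k(x',w'):=I_{v(w')}(V_k),\qquad\varphi(x',w'):=I_{v(w')}(V).
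\]
These functions are smooth, and $\varphi_k\to\varphi$ in $C^2$. We have
$\varphi_k(x',w')\ge e(x',v(w'))$, with equality at $(x_k,w_k)$. Hence
$\varphi_k(\cdot,\nabla u_k)$ has a local minimum at $x_k$.

We claim that $\varphi(x,\cdot)$ has a nonzero gradient at $w$, and a negative
definite Hessian on the orthogonal complement of that gradient. Write
$\Phi(v'):=I_{v'}(V)$ for $v'\in T_x\M$. By Lemma~\ref{lem:gron}, the first two
derivatives of $\Phi$ at $v$ are bounded by $E$. By scaling,
\[
\Phi(av)=a\int_0^a\big(|\widetilde V_a'|^2
-\ip{K_v\widetilde V_a}{\widetilde V_a}\big)\,ds,
\qquad\widetilde V_a(s):=V(s/a).
\]
Differentiate at $a=1$, using $I_v(V)=0$ and
$\partial_a\widetilde V_a=-sV'$. This gives
\[
r\,\partial_\theta\Phi(v)=|V'(1)|^2+2\big[\ip{V'}{-sV'}\big]_0^1=-|V'(1)|^2 .
\]
So $\partial_\theta\Phi(v)\le-1/E$. Along a line $w+t\eta$ with $|\eta|=1$, in
the notation of \eqref{acc},
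\[
\dot v=\dot r\theta+r\dot\theta,\qquad
\ddot v=\ddot r\theta+2\dot r\dot\theta+r\ddot\theta .
\]
If $\partial_\eta\varphi=D\Phi(\dot v)$ vanishes, then $|\dot r|\le E$. In that
case \eqref{acc} and \eqref{E} give
\[
\partial_\eta^2\varphi\le\ddot r\,\partial_\theta\Phi+E\le-E^{-1}\cosh^2r+E<0,
\]
which proves the claim.

The same claim holds for $\varphi\circ\iota(y,\cdot)$ at $q$. Indeed, for
geodesics ending at $y$, Lemma~\ref{lem:gron} applies with $s_0=1$. Its condition
(b) holds because the first covariant derivative of our frame, and the symmetric
part of its second, vanish at $x$. The frame is parallel along $\gamma_v$ near
$x$, so the scaling computation applies to the reversed geodesic and gives
$-|V'(0)|^2$. The rest is unchanged.

Choose $N$ so large that $\psi:=-e^{-N\varphi}$ satisfies
$\nabla_w^2\psi(x,w)<0$ and $\nabla_q^2\psi^*(y,q)<0$. Let
$\psi_k:=-e^{-N\varphi_k}$. For some $b>0$ and all large $k$, the corresponding
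Hessians of $\psi_k$ at $(x_k,w_k)$ and of $\psi_k^*$ at $\iota(x_k,w_k)$ are at
most $-b\,\Id$. Apply Lemma~\ref{lem:div} at $x_k$, where $\hat\psi_k$ has a
local minimum. The left side is $\tr(W^{-1}\nabla^2\hat\psi_k)\ge0$. With $C$ and
$C'$ independent of $k$, and using $\nabla^2u_k,\nabla^2u_k^*\ge-\Id$, we obtain
\[
0\le\tr\big(\nabla_w^2\psi_k\,\nabla^2u_k\big)
+\tr\big(\nabla_q^2\psi_k^*\,\nabla^2u_k^*\big)+C
\le-b\,\tr\nabla^2u_k(x_k)+C'.
\]
Therefore $\tr A_{x_k}(w_k)\ge-\tr\nabla^2u_k(x_k)\ge-C'/b$. This contradicts
Lemma~\ref{lem:blow}.

\smallskip\noindent\emph{Step 2: a priori estimates.}
On the compact set of Step~1, all derivatives of $A$ and $\beta$ are bounded,
uniformly in $t$. The bound on $W$ is now that of \citet{MTW}; we include the
argument. Let $Z$ be the maximum over $\M$ of the largest eigenvalue of $W$, and
assume that $Z\ge1$. At a maximum point, choose an orthonormal basis that
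diagonalizes $W$, with $W_{11}=Z$. Put $W^{ii}:=1/W_{ii}$ and
$\Theta:=\sum_iW^{ii}$. Subscripts on $u$ denote covariant derivatives. Since
$u_{ij}=W_{ij}+O(1)$, the chain rule gives
\begin{equation}\label{chain}
\nabla_k\nabla_kW_{ii}=u_{iikk}+\sum_l(\partial_{w_l}A_{ii})\,u_{lkk}
+(\partial_{w_k}^2A_{ii})\,W_{kk}^2+O(Z).
\end{equation}
Third derivatives of $u$ commute up to $O(1)$, and fourth derivatives up to
$O(Z)$. At the maximum point, $\nabla_lW_{11}=0$, so $u_{l11}=O(Z)$.
Differentiating \eqref{MA} once gives $\sum_iW^{ii}u_{lii}=O(Z+Z\Theta)$.
Differentiating it twice, and using the concavity of $\log\det$, gives
$\sum_iW^{ii}\nabla_1\nabla_1W_{ii}\ge-CZ^2$. By \eqref{chain} and \eqref{mtw},
\begin{align*}
0\ge\sum_iW^{ii}\nabla_i\nabla_iW_{11}
&\ge-Z^2\sum_iW^{ii}\partial_{w_1}^2A_{ii}-C(Z^2+Z\Theta)\\
&\ge\tfrac14Z^2\Theta-C'(Z^2+Z\Theta).
\end{align*}
So either $Z\le8C'$ or $\Theta\le8C'$. In the second case, all eigenvalues of $W$
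are bounded below while $\det W$ is bounded above, and $Z$ is again bounded.

Equation \eqref{MA} is thus uniformly elliptic, and it is concave in $\nabla^2u$.
Normalize $u$ to have mean zero. The Evans--Krylov estimate
\citep[Theorem~17.14]{GT}, which bounds the $C^{2,\alpha}$ norm of a solution of
such an equation in terms of its $C^2$ norm, and Schauder theory then bound $u$
in every $C^k$, uniformly in $t\in\mathcal R$.

\smallskip\noindent\emph{Step 3: $\mathcal R$ is closed.}
Let $t_k\in\mathcal R$ tend to $t$. Along a subsequence, the regular pairs
converge to a conjugate pair $(u,u^*)$, with $u_k\to u$ in $C^\infty$. The limit
solves \eqref{MA} for $(f_1,f^t)$, with $W>0$ and
$\nabla u(x)\in\cD_x\cap\cN_x$. The graph of $T(x):=\Exp_x\nabla u(x)$ lies in
the contact set. By \eqref{twist}, it is the whole contact set, and the minimizing
geodesic from $x$ to $T(x)$ is unique. So $T(x)\notin\Cut(x)$. Finally, $T$ is a
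local diffeomorphism, hence a covering. Integrating $f^t(T)|\det DT|=f_1$ shows
that it has one sheet.

\smallskip\noindent\emph{Step 4: $\mathcal R$ is open.}
Let $u_0$ be regular for $(f_1,f^{t_0})$. For $u$ close to $u_0$ in
$C^{2,\alpha}$, the map $T_u(x):=\Exp_x\nabla u(x)$ is a diffeomorphism, and
$\nabla u(x)$ is interior to $\cD_x$. The map
\[
(u,t)\mapsto f^t(T_u)\,|\det DT_u|-f_1
\]
takes values in the $C^\alpha$ functions of mean zero. By \eqref{WB}, a variation
$\phi$ of $u_0$ changes $T$, to first order, by $DT\,W^{-1}\nabla\phi$. The
linearization at $(u_0,t_0)$ is therefore $\phi\mapsto\dv(f_1W^{-1}\nabla\phi)$,
an isomorphism between the mean-zero subspaces of $C^{2,\alpha}$ and $C^\alpha$.
The implicit function theorem gives a zero $u$ for each $t$ near $t_0$, and $u$
is smooth by elliptic regularity.

It remains to identify the contact set. For $u=u_0$, the function
\[
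(x,x')\mapsto u(x')+c(x',T_u(x))-u(x)-c(x,T_u(x))
\]
is positive off the diagonal. This persists for $u$ close to $u_0$. In a fixed
neighborhood of the diagonal, the function has positive definite Hessian in $x'$,
and its gradient in $x'$ vanishes at $x'=x$. Outside that neighborhood, positivity
persists by compactness. Hence $u$ and $u^*(T_u(x)):=-u(x)-c(x,T_u(x))$ form a
conjugate pair whose contact set is the graph of $T_u$. This pair is regular.\qed

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:stab}.}
Suppose that no such $\omega$ exists. Then there are $\mu_k\in\fP^+$ and
$\nu_k\in\fP^-$ with maps $T_k$, measures $\mu_k',\nu_k'$ with
$\dBL(\mu_k,\mu_k')+\dBL(\nu_k,\nu_k')\to0$, and contact points $(x_k,y_k)$ for
$(\mu_k',\nu_k')$ with $d(y_k,T_k(x_k))\ge\delta>0$. Pass to a subsequence along
which the measures and optimal plans converge weakly, the normalized potentials
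converge uniformly, and $(x_k,y_k,T_k(x_k))\to(x,y,y')$. The two sequences of
problems have the same limit $(\mu,\nu)\in\fP^+\times\fP^-$. Each limiting pair is
conjugate, and its contact set carries the corresponding limiting plan. Both are
thus pairs of potentials for $(\mu,\nu)$. Theorem~\ref{thm:reg}(i) gives
$y=T(x)=y'$, a contradiction.\qed

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:pop}.}
The laws $(1-t)\rU+t\rP$ belong to $\fP^+\cap\fP^-$. Their quantile functions are
homeomorphisms by Theorem~\ref{thm:reg}(ii). By Proposition~\ref{prop:stab}, they
depend continuously on $t$ in the uniform topology, and they join the identity to
$\Qb$. Together with Theorem~\ref{thm:reg}(iii) and $\Qb\#\rU=\rP$, this proves
(i) and (ii). Isometries preserve $c$ and $\rU$, so (iii) follows from
uniqueness.\qed

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:GC}.}
Let $\rP\n$ be the empirical law. An optimal labeling defines an optimal plan
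between $\rP\n$ and $\rU\n$. By Proposition~\ref{prop:stab}, each maximum in (i)
is at most $\omega(\dBL(\rP\n,\rP)+\dBL(\rU\n,\rU))$. The functions defining
$\dBL$ admit a finite $a/4$-net in the uniform norm, for each $a>0$. Hoeffding's
inequality then gives $\Pr\{\dBL(\rP\n,\rP)>a\}\le C(a)e^{-na^2/8}$, uniformly in
$\rP$. Summing over $n\ge n_0$ proves (i).

For distinct gridpoints $G$ and $G'$, the function $c(\cdot,G)-c(\cdot,G')$ is
smooth outside the closed null set $\Cut(G)\cup\Cut(G')$. Its gradient does not
vanish there, because $\Exp_x(-\nabla_xc(x,G))=G$. Its level sets are therefore
null. If two labelings differ at the index $i$, conditioning on the other
observations shows that their costs coincide with probability zero. So the optimal
labeling is almost surely unique. Given the unordered sample, it determines a
bijection between the observed points and the grid, and all $n!$ orderings of the
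sample are equally likely. This proves (ii).\qed

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:QR}.}
By Proposition~\ref{prop:stab},
$\sup_zd(\Qb(z\,|\,x),\Qb(z\,|\,x'))\le\omega(\dBL(\rP_x,\rP_{x'}))$, which gives
(i). The same proposition bounds the maximum in (ii) by
$\omega(\dBL(\rU^{(N)},\rU)+\dBL(\rP_x\n,\rP_x))$. For $\tau>0$, the tube
$\mathbb C^{\rU}(\tau)$ is the closure of its interior, so
$\mathfrak G^{(N)}\cap\mathbb C^{\rU}(\tau)$ converges to it in Hausdorff
distance. The last assertion now follows from the H\"older estimate for
$\Qb(\cdot\,|\,x)$, which is uniform in $x$.\qed

\end{document}
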